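\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}

\newtheorem{Proposition}{Proposition}[subsection]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem*{Theorem}{Theorem}
\theoremstyle{definition}
\newtheorem{Definition}[Proposition]{Definition}
\newtheorem{Notation}[Proposition]{Notation}
\newtheorem{Example}[Proposition]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Fb}{\overline{\mathbb{F}}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\p}{\mathfrak{p}}
\DeclareMathOperator{\hgt}{ht}

\begin{document}

\title[A second gap for the heights of dynamical sequences]{Iteration of rational maps and a second gap for the heights of dynamical sequences}
\author{Claude}
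\date{Autonomous unpublished manuscript}

\begin{abstract}
A dynamical sequence is obtained by evaluating a rational map along an orbit of a rational self-map of a variety over a number field. Bell, Hu and Satriano proved that its height is either bounded or infinitely often at least of order $\log n$. We prove that a second gap follows. Either the sequence is given by rational functions of $n$ on residue classes, or its mean height on every long interval $I$ is at least $|I|^{c}$, with $c>0$. When the maps are morphisms we obtain the optimal lower bound, which is linear. In particular, the height grows on average at least like a power of $n$ along every orbit whose Zariski closure has dimension at least two.
\end{abstract}

\maketitle
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}

\subsection{Dynamical sequences and the growth of their heights}

Let $K$ be a number field. A \emph{dynamical sequence} over $K$, of dimension at most $d$, is a sequence $(a_n)_{n\in\N}$ in $\PP^s(K)$ of the form
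\begin{equation}\label{eq:dyn}
a_n=\phi(x_n),\qquad x_{n+1}=f(x_n).
\end{equation}
Here $X$ is a quasi-projective variety over $K$, possibly reducible, of dimension at most $d$; $X^\circ\subset X$ is open; $f:X^\circ\to X$ and $\phi:X^\circ\to\PP^s$ are morphisms; and all the $x_n$ lie in $X^\circ(K)$. Linear recurrence sequences, coefficients of $D$-finite series (from some index on), and solutions of rational difference equations are of this form.

Let $h$ be the absolute logarithmic Weil height. Lower bounds for $h(a_n)$ have been studied from two sides.

(a) Bell, Ghioca and Satriano \cite{BGS} conjectured that a dynamical sequence with infinitely many values satisfies
\begin{equation}\label{eq:firstgap}
\limsup_{n\to\infty}\frac{h(a_n)}{\log n}>0 .
\end{equation}
They proved this height gap when $f$ is a morphism, and Bell, Hu and Satriano \cite{BHS} proved it in general. Finer results on slow growth are known for coefficients of $D$-finite series \cite{BNZ1,BNZ2,BCNZ}.

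(b) For a Zariski dense orbit, the conjecture of Kawaguchi and Silverman \cite{KS} predicts that $\max(1,h(x_n))^{1/n}$ tends to the first dynamical degree $\lambda_1(f)$. Many cases are known (see \cite{Ma}). When $\lambda_1(f)=1$, it predicts no lower bound.

The order $\log n$ in (\ref{eq:firstgap}) is attained by $a_n=n$. To our knowledge, nothing beyond this order was known for arbitrary rational maps. For instance, it was not known whether a dynamical sequence can have height of order $(\log n)^2$, or whether a dense orbit of a map with $\lambda_1(f)>1$ can have height $O(\log n)$. This paper answers the following question: which dynamical sequences have logarithmic height, and is there a gap between them and the others?

\subsection{Principles of the proof}

We study $\phi\circ f^n$ as a function of the number $n$ of iterations, in two ways.

(a) Near a point which is fixed modulo $p$ (\S2). For a suitable power $\sigma$ of $f^*$, the operator $\sigma^2-\sigma$ is a contraction of the local ring. This forces certain determinants formed with the iterates to be very small. If their size is also small, they vanish, and the iterates depend rationally on $n$. The contraction is a variant of the lemma of Bell and Poonen on $p$-adic interpolation of iterates \cite{Be,Po}; approximate interpolation for non-\'etale maps also appears in \cite{Hu}. The use of determinants follows the rationality criteria of Kronecker, Borel and Dwork.

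For morphisms this is enough. An orbit of a rational map, however, can meet the indeterminacy locus modulo every prime, as happens for the map $(n,y)\mapsto(n+1,y+1/n)$ which generates the harmonic sums. Following Amerik \cite{Am}, we then use a fixed point supplied by a theorem of Hrushovski. It is unrelated to the orbit. So we need to know that the \emph{functions} $\phi\circ f^n$ have small size, and not only their values on one orbit.

(b) Along subvarieties which contain many points of the orbit (\S3). On such a subvariety, either some iterate has large degree or none has. In the first case, points of small height are rare, by the determinant method of Bombieri, Pila and Heath-Brown \cite{BP,HB}. In the second case, the pigeonhole argument of the weak dynamical Mordell--Lang theorem \cite{BGT} applies with only polynomial losses. Both cases lower the dimension. Thus an orbit of small height is in general position, and the iterates can be recovered from it by interpolation.

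We compare the two in \S4.

\subsection{Some definitions}

A dynamical sequence is \emph{regular} if one can take $X^\circ=X$ in (\ref{eq:dyn}).

A sequence $(a_n)$ in $\PP^s(K)$ is \emph{quasi-rational} if there are $q\geq1$ and morphisms $R_0,\dots,R_{q-1}:\PP^1\to\PP^s$ over $K$ such that $a_n=R_\rho(n)$ for all large $n\equiv\rho \pmod q$. For these $n$ we then have
\begin{equation}\label{eq:qr}
h(a_n)=\deg(R_\rho)\log n+O(1).
\end{equation}

An \emph{interval} is a finite set of consecutive elements of $\N=\{0,1,2,\dots\}$.

\subsection{Results}

\begin{Theorem}
Let $(a_n)$ be a dynamical sequence over $K$, of dimension at most $d$.

\emph{(i) (rational maps)} There is $c>0$, depending only on $d\,[K:\Q]$, with the following property. If $(a_n)$ is not quasi-rational, then every sufficiently long interval $I$ satisfies
\begin{equation}\label{eq:main1}
\frac1{|I|}\sum_{n\in I}h(a_n)\geq |I|^{c}.
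\end{equation}

\emph{(ii) (morphisms)} If $(a_n)$ is regular and not quasi-rational, then
\begin{equation}\label{eq:main2}
\limsup_{n\to\infty}\frac{h(a_n)}{n}>0 .
\end{equation}

\emph{(iii) (classification)} The following are equivalent: $(a_n)$ is quasi-rational; $h(a_n)=O(\log n)$; $h(a_n)=o(n^c)$. The upper limit in (\ref{eq:firstgap}) always belongs to $\N\cup\{\infty\}$.
\end{Theorem}

A quasi-rational sequence lies on finitely many curves. Taking for $\phi$ an embedding, we see that the heights of the points of any orbit whose closure has dimension at least two satisfy (\ref{eq:main1}), and (\ref{eq:main2}) if $f$ is a morphism. No hypothesis on the dynamical degrees is needed.

The sequence $2^n$ shows that (\ref{eq:main2}) is optimal. The exponent $c$ given by our proof is small, and we do not know whether (\ref{eq:main2}) holds without regularity. Since (\ref{eq:main1}) concerns means, it does not imply the $\liminf$ version of (\ref{eq:firstgap}) conjectured in \cite{BGS}. An application to difference equations is given in Example \ref{ex:diff}.

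\section{Preliminaries}

We fix notation for degrees and heights, and we reduce (\ref{eq:main1}) to a special class of sequences.

\subsection{Degrees and heights}

For a polynomial $G$ with integer coefficients, $\deg G$ is the total degree and $\|G\|$ is the sum of the absolute values of the coefficients. The degree of a closed subset $Z$ of an affine space over $\Q$ is the sum of the degrees of its geometric irreducible components. We use three standard facts \cite{He}.

(D1) The closure of the image of $Z$ under a coordinate projection has degree at most $\deg Z$.

(D2) $\deg(Z\cap Z')\leq\deg Z\cdot\deg Z'$.

(D3) $Z$ is the set of common zeros of polynomials over $\Q$ of degree at most $\deg Z$.

Let $t=(t_1,\dots,t_e)$ be algebraically independent over $\Q$, with $e\geq0$. If $\chi$ is algebraic over $\Q(t)$, let $M_\chi\in\Z[t,S]$ be the irreducible polynomial, unique up to sign, such that $M_\chi(t,\chi)=0$. Put $\hgt(\chi)=\deg_tM_\chi/\deg_SM_\chi$. Then
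\begin{equation}\label{eq:ht1}
\hgt(\chi)\leq\deg M_\chi\leq[\Q(t,\chi):\Q(t)]\,(1+\hgt(\chi)).
\end{equation}
By Gauss's lemma, $\hgt$ is the Weil height attached to the product formula on the function field of $\PP^e$ (\cite{La}, Chapter 3). Hence, for $\chi\neq0$ and for any nonzero polynomial $G$ over $\Q$,
\begin{equation}\label{eq:ht2}
\hgt(1/\chi)=\hgt(\chi),\qquad \hgt(G(\chi_1,\dots,\chi_k))\leq\deg G\cdot\sum_l\hgt(\chi_l).
\end{equation}

\subsection{Reduction to minimal sequences}

\begin{Definition}
A sequence (\ref{eq:dyn}) is \emph{minimal} if $K=\Q$, $\phi$ has values in $\A^1$, $X$ is geometrically integral, and $\{x_{m+qn}:n\in\N\}$ is dense in $X$ for all $m\geq0$ and $q\geq1$. In this case $f$ is dominant.
\end{Definition}

\begin{Lemma}\label{lem:red}
Let $(a_n)$ be a dynamical sequence over $K$, of dimension at most $d$, which is not quasi-rational. There are integers $m\geq 0$, $q\geq1$ and a minimal sequence $(b_n)$, of dimension at most $d\,[K:\Q]$ and not quasi-rational, such that $h(b_n)=O(h(a_{m+qn})+1)$.
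\end{Lemma}

\begin{proof}
Let $\nu$ be a norm form of an extension of $K$ of degree $s+1$. It has no zero in $\PP^s(K)$. For each monomial $\mu$ of degree $s+1$, the sequence $(\mu/\nu)(a_n)$ is dynamical, has values in $K$, and has height $O(h(a_n)+1)$. These sequences are coordinates of a Veronese image of $(a_n)$, so one of them is not quasi-rational. Thus we can assume that $\phi$ has values in $\A^1$.

By restriction of scalars, the coordinates of $a_n$ in a basis of $K/\Q$ are dynamical sequences over $\Q$ of dimension at most $d\,[K:\Q]$. Their heights are $O(h(a_n)+1)$, and one of them is not quasi-rational. Thus we can assume $K=\Q$.

Choose $m,q$ such that the closure $Z$ of $\{x_{m+qn}:n\in\N\}$ is minimal for inclusion. Every subprogression is then dense in $Z$. Where it is defined, $f^q$ sends each component of $Z$ into a component of $Z$. So some subprogression lies in one component, and $Z$ is irreducible. Its rational points are dense, so it is geometrically irreducible. For $0\leq\rho<q$, the restrictions of $f^q$ and $\phi\circ f^\rho$ to $Z$ show that $(a_{m+\rho+qn})_n$ is minimal. One of these $q$ sequences is not quasi-rational.
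\end{proof}

\subsection{The ring of the orbit}\label{sec:ring}

Consider a minimal sequence. Every open subset of $X$ which contains the orbit contains an affine open subset which contains the orbit. Indeed, define its complement in a projective closure by forms $F_i$ of equal positive degree, and remove the zero set of $\sum F_i^2$. So we take $X$ affine and regard $f$ as a rational map.

Let $\OO\subset\Q(X)$ be the ring of functions which are regular at every $x_n$. Each of them has a denominator which vanishes at no $x_n$: take the sum of the squares of generators of its ideal of denominators. Hence $\OO$ is a localization of $\Q[X]$. It is stable under $\tau=f^*$. We put
$$\phi_i=\tau^i(\phi)\in\OO,\qquad\text{so that}\qquad\phi_i(x_n)=a_{n+i}.$$

The next lemma refines the Noetherian argument of \cite{BGS,BHS}, by which finitely many consecutive terms determine the following ones. Given $r$, we write $\pi_i=(\phi_i,\dots,\phi_{i+r-1})$. For a prime $\p$ of $\OO$, we let $W_i(\p)\subset\A^r$ be the irreducible closed set defined by the polynomials $Q$ such that $Q(\pi_i)\in\p$.

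\begin{Lemma}\label{lem:memory}
There is $r\geq1$ with the following properties.

\emph{(i)} If $W_0(\p)=W_0(\p')$, then $W_i(\p)=W_i(\p')$ for all $i$.

\emph{(ii)} There is a finite set of pairs $(u,v)$ of polynomials in $r$ variables over $\Q$ such that, for each $\p$, one pair satisfies $v(\pi_0)\notin\p$ and $v(\pi_0)\phi_r-u(\pi_0)\in\p$.
\end{Lemma}

\begin{proof}
The ring $\OO\otimes_\Q\OO$ is Noetherian. So the ideal generated by all the $\phi_i\otimes1-1\otimes\phi_i$ is generated by those with $i<r$, for some $r$. Thus two homomorphisms from $\OO$ to a commutative ring which agree on $\pi_0$ agree on all the $\phi_i$.

Let $k,k'$ be the residue fields of $\p,\p'$, and let $k_0$ be the function field of $W_0(\p)$. For (i), apply this property to the two maps $\OO\to k\otimes_{k_0}k'$, whose kernels are $\p$ and $\p'$. For (ii), take $\p'=\p$. We get $\phi_r\otimes1=1\otimes\phi_r$ in $k\otimes_{k_0}k$, so the image of $\phi_r$ lies in $k_0$. This gives a pair $(u,v)$ for $\p$. The same pair serves for all primes which contain $\p$ but not $v(\pi_0)$. By Noetherian induction, finitely many pairs suffice.
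\end{proof}

We fix $r$. After shrinking $X$ again, we fix a closed embedding of $X$ in an affine space whose first $r$ coordinates are $\pi_0$.

\begin{Notation}
A \emph{subvariety} will mean an irreducible closed subset $Z\subset X$ which contains some $x_n$. It corresponds to a prime $\p$ of $\OO$ with residue field $\Q(Z)$. We put $W_i(Z)=W_i(\p)$ and $F_Z=\Q(\pi_0)\subset\Q(Z)$. We choose a subfamily $t_Z$ of $\pi_0$ which is a transcendence basis of $F_Z$, and we write $\hgt_Z$ for the corresponding height.
\end{Notation}

\begin{Lemma}\label{lem:jump}
There is $B\geq1$ such that, for every subvariety $Z$, the field $F_Z$ contains the restrictions of all the $\phi_i$, we have $[F_Z:\Q(t_Z)]\leq\deg Z$, and
$$\hgt_Z(\phi_i)\leq\deg Z\quad(i<r),\qquad \hgt_Z(\phi_{i+r})\leq B\max_{i\leq l<i+r}\hgt_Z(\phi_l)\quad(i\geq0).$$
\end{Lemma}

\begin{proof}
Lemma \ref{lem:memory} (ii), applied to the prime $\tau^{-i}(\p)$, gives $\phi_{i+r}=u(\pi_i)/v(\pi_i)$ in $\Q(Z)$, with $(u,v)$ in a fixed finite set. This proves the first assertion and, by (\ref{eq:ht2}), the last one. The two others follow from (D1) and (D2).
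\end{proof}

\section{Iteration near a fixed point modulo $p$}

After two lemmas (\S2.1), we prove (\ref{eq:main2}) in \S2.2. In \S2.3 we bound from below the size of the iterates of a rational map.

\subsection{A contraction and its determinants}

\begin{Lemma}\label{lem:contr}
Let $(A,\m)$ be a Noetherian local ring with finite residue field, let $\tau$ be a local endomorphism of $A$, and let $\kappa\geq1$ be an integer. There is $q\geq1$ such that $\sigma=\tau^q$ satisfies
$$\sigma^n(\sigma-1)^k(A)\subset\m^{\kappa k}\qquad\text{for all }n\geq k\geq0 .$$
\end{Lemma}

\begin{proof}
The ring $A/\m^{\kappa+1}$ is finite, so some power $\sigma$ of $\tau$ induces an idempotent map on it. The additive map $\theta=\sigma^2-\sigma$ sends $A$ into $\m^{\kappa+1}$ and satisfies $\theta(ab)=\theta(a)\sigma^2(b)+\sigma(a)\theta(b)$. By induction on $j$, we get $\theta(\m^j)\subset\m^{j+\kappa}$. Finally, $\sigma^n(\sigma-1)^k=\theta^k\sigma^{n-k}$.
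\end{proof}

We denote by $\nabla$ the forward difference, $\nabla w(i)=w_{i+1}-w_i$. From $\binom ki\binom il=\binom kl\binom{k-l}{i-l}$ we get
\begin{equation}\label{eq:leibniz}
\sum_{i=0}^k(-1)^{k-i}\binom ki\binom il w_i=\binom kl\,\nabla^{k-l}w(l)\qquad(k\geq l),
\end{equation}
and the left-hand side is zero for $k<l$.

\begin{Lemma}\label{lem:det}
Let $\mathfrak a$ be an ideal of a commutative ring, and let $J\geq2L-1$. Let $w_0,\dots,w_J$ satisfy $\nabla^kw(l)\in\mathfrak a^k$ whenever $k+l\leq J$. Then all the minors of order $2L$ of the matrix
\begin{equation}\label{eq:matrix}
\left(\ \binom il\ \ \middle|\ \ \binom il w_i\ \right)_{0\leq i\leq J,\ 0\leq l<L}
\end{equation}
belong to $\mathfrak a^{L^2}$.
\end{Lemma}

\begin{proof}
Replace the row of index $k$ by the $k$-th difference of the rows at $0$. This operation is unimodular, so it preserves the ideal generated by the minors. By (\ref{eq:leibniz}), the left block becomes $(\delta_{kl})$, and the entry $(k,l)$ of the right block lies in $\mathfrak a^{k-l}$ for $k\geq l$. A nonzero minor must use the rows $0,\dots,L-1$. It then equals a minor of the right block, with distinct rows $k_0,\dots,k_{L-1}\geq L$. We conclude because $\sum_l(k_l-l)\geq L^2$.
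\end{proof}

Over a field of characteristic zero, if the matrix (\ref{eq:matrix}) has rank less than $2L$, then there are polynomials $U$ and $V\neq0$, of degree less than $L$, such that $V(i)w_i=U(i)$ for $0\leq i\leq J$.

\subsection{The case of morphisms}

\begin{Proposition}\label{prop:rat}
Let $v$ be the valuation of $K$ at an unramified prime above $p$, with $v(p)=1$, and let $\kappa=13[K:\Q]$. Let $(b_n)$ be a sequence in $K$ such that $h(b_n)=o(n)$ and $v(\nabla^kb(n))\geq\kappa k$ for $n\geq k\geq0$. Then $b_n$ is a rational function of $n$ for large $n$.
\end{Proposition}

\begin{proof}
Recall that $v(\beta)\log2\leq[K:\Q]\,h(\beta)$ for $\beta\in K^*$. Apply Lemma \ref{lem:det} with $J=4L$ and $w_i=b_{4L+i}$. Each minor has valuation at least $\kappa L^2$. It has degree at most one in each of $2L$ of the $w_i$, so its height is at most $\log((2L)!\,2^{8L^2})+o(L^2)$. This is less than $9L^2$ for large $L$. Since $13\log 2>9$, the minors vanish.

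So for large $L$ there are $U_L$ and $V_L\neq0$ in $K[T]$, of degree less than $L$, with $V_L(n)b_n=U_L(n)$ for $4L\leq n\leq8L$. The polynomial $U_LV_{L+1}-U_{L+1}V_L$ has degree less than $2L$ and at least $4L-3$ zeros. Hence $U_L/V_L$ is eventually a fixed fraction $U/V$, with $U,V\in\OO_K[T]$. Put $c_n=V(n)b_n-U(n)$. On $[4L,8L]$ we have $V_L(n)c_n=0$, so fewer than $L$ of these $c_n$ are nonzero.

Suppose that $c_m\neq0$ with $m$ large, and choose $L$ with $4L\leq m\leq8L$. Let $E(T)=\prod(T-n)$, over the $n\neq m$ in $[4L,8L]$ such that $c_n\neq0$. Then
$$\nabla^{4L}(Ec)(4L)=\pm\binom{4L}{m-4L}E(m)\,c_m .$$
The integer $E(m)$ divides $(m-4L)!\,(8L-m)!$. So the factor in front of $c_m$ divides $(4L)!$ and has valuation at most $4L$.

On the other hand, $EU$ and $EV$ have degree at most $2L$. Thus $\nabla^{4L}(EU)=0$, and $(EV)(4L+i)$ is an $\OO_K$-linear combination of the $\binom il$ with $l\leq2L$. By (\ref{eq:leibniz}), the left-hand side above has valuation at least $2\kappa L$. Therefore $v(c_m)\geq(2\kappa-4)L\geq m$. This contradicts $h(c_m)=o(m)$.
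\end{proof}

Let us prove part (ii) of the Theorem. Let $(a_n)$ be regular with $h(a_n)=o(n)$. We must show that it is quasi-rational. Spread out $X$, $f$, $\phi$ and $x_0$ over a ring $\OO_K[1/m]$, and reduce modulo an unramified prime of this ring. The reduced orbit is eventually periodic. It suffices to treat the residue classes of $n$ separately. So, after dropping some terms and replacing $f$ by an iterate, we can assume that all the $x_n$ reduce to one closed point $\xi$ of the model.

Let $A$ be the local ring at $\xi$. Then $f^*$ is a local endomorphism of $A$, and each $x_n$ gives a local homomorphism from $A$ to the valuation ring. Choose a standard affine chart of $\PP^s$ containing $\phi(\xi)$, and let $\psi\in A$ be a coordinate of $\phi$ in this chart. Take $q$ from Lemma \ref{lem:contr}, with $\kappa=13[K:\Q]$. For each $\rho<q$, Proposition \ref{prop:rat} applies to $b_n=\psi(x_{\rho+qn})$. Hence $(a_n)$ is quasi-rational.

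\subsection{The case of rational maps}

We consider a minimal sequence, with the notation of \S\ref{sec:ring}. Here $t=t_X=(t_1,\dots,t_e)$, $F=F_X$, and the polynomials $M_{\phi_i}$ are relative to $t$.

\begin{Lemma}\label{lem:fixed}
There is a Noetherian local ring $(A,\m)$ with finite residue field, contained in $\Q(X)$ and containing $\phi$, such that:

\emph{(i)} $\tau$ induces a local endomorphism of $A$;

\emph{(ii)} if a nonzero $G\in\Z[t]$ lies in $\m^k$ and its coefficients are at most $H$ in absolute value, then $k\leq\deg G+\log_2H$.
\end{Lemma}

\begin{proof}
We use the following theorem (\cite{Hr}; \cite{Va}, Theorem 0.1). Let $Y$ be a geometrically irreducible variety over $\mathbb F_p$, and let $c_1,c_2:Y'\to Y_{\Fb}$ be dominant morphisms from an irreducible variety. Then for all large $k$ there is $z\in Y'(\Fb)$ such that $c_2(z)=\mathrm{Fr}^k(c_1(z))$, where $\mathrm{Fr}$ is the Frobenius.

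Let $\mathcal X$ be the closure of $X$ in affine space over $\Z$. Let $\mathcal V\subset\mathcal X$ be a dense open subset on which $f$ is a morphism to $\mathcal X$ and $t$ is a smooth morphism to $\A^e_\Z$. For a large prime $p$, the fibre $\mathcal X_p$ is geometrically integral, $\mathcal V_p$ is nonempty, and $f:\mathcal V_p\to\mathcal X_p$ is dominant. The theorem gives $z\in\mathcal V(\Fb)$ such that $f(z)$ is conjugate to $z$ over $\mathbb F_p$. So the closed point of $\mathcal V$ below $z$ is fixed by $f$. Its local ring $A$ satisfies (i).

The rings $A$ and $A/pA$ are regular. Hence the $\m$-adic order is additive, and $p$ has order one. Write $G=p^jG_0$ with $G_0\not\equiv0\pmod p$, so that $j\leq\log_2H$. By smoothness, $t-t(z)$ is part of a system of local parameters of $\mathcal X_{\Fb}$ at $z$. So the order of $G_0$ is at most the multiplicity of $G_0\bmod p$ at $t(z)$, which is at most $\deg G$.
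\end{proof}

\begin{Proposition}\label{prop:size}
Suppose that the minimal sequence $(a_n)$ is not quasi-rational. There is $q\geq1$ such that, for every integer $L\geq1$, some $i<4qL$ satisfies
$$\max\big(\deg M_{\phi_i},\ \log\|M_{\phi_i}\|\big)>L .$$
\end{Proposition}

\begin{proof}
Let $\delta=[F:\Q(t)]$. Take $A$ from Lemma \ref{lem:fixed}, and $\sigma=\tau^q$ from Lemma \ref{lem:contr} with $\kappa=11\delta$. Suppose that the conclusion fails for some $L$. Put $w_i=\sigma^{2L+i}(\phi)$, and let $\Delta\in F$ be the determinant of (\ref{eq:matrix}) with $J=2L-1$. By Lemma \ref{lem:det}, $\Delta\in\m^{\kappa L^2}$.

(a) We show that $\Delta=0$. Let $\ell_i\in\Z[t]$ be the leading coefficient of $M_{w_i}$ in $S$. Then $\ell_iw_i$ is integral over $\Z[t]$, and so is $\Delta'=\ell_0\cdots\ell_{2L-1}\Delta$. The characteristic polynomial of $\Delta'$ for $F/\Q(t)$ has coefficients in $\Z[t]\subset A$. Hence the norm $G$ of $\Delta'$ lies in $\Z[t]\cap\m^{\kappa L^2}$.

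Let $\zeta\in\mathbb C^e$ have algebraically independent coordinates, and put $\rho=\max(1,|\zeta_1|,\dots,|\zeta_e|)$. In any complex embedding of $F$ which sends $t$ to $\zeta$, both $|\ell_i|$ and $|\ell_iw_i|$ are at most $\exp(L)\rho^L$, by Cauchy's bound for roots. So
$$|\Delta'|\leq(2L)!\prod_{i<2L}2^i\exp(L)\rho^L\leq\exp(6L^2)\rho^{2L^2}.$$
By continuity, $|G(\zeta)|\leq\exp(6\delta L^2)\rho^{2\delta L^2}$ for all $\zeta\in\mathbb C^e$. Thus $\deg G\leq2\delta L^2$, and the coefficients of $G$ are at most $\exp(6\delta L^2)$. Since $2+6/\log2<11$, Lemma \ref{lem:fixed} (ii) gives $G=0$. Hence $\Delta=0$.

(b) We show that $(a_n)$ is quasi-rational, which is a contradiction. By (a), there are $U$ and $V\neq0$ in $\Q(X)[T]$, of degree less than $L$, with $V(i)w_i=U(i)$ for $0\leq i<2L$. Applying $\sigma$ gives $V^\sigma(i)w_{i+1}=U^\sigma(i)$. So the polynomial
$$U(T+1)V^\sigma(T)-V(T+1)U^\sigma(T),$$
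of degree at most $2L-2$, vanishes at $0,\dots,2L-2$. It is zero, and $R=U/V$ satisfies $R(T+1)=R^\sigma(T)$.

Choose $i_0<L$ with $V(i_0)\neq0$. Then $R(i_0)=w_{i_0}$. By induction, $R$ is regular at every integer $i\geq i_0$, with value $w_i$. Hence $V(i)w_i=U(i)$ for all $i\geq i_0$. We can assume $U,V\in\OO[T]$. By minimality, each class modulo $q$ contains an $n$ such that the leading coefficient of $V$ does not vanish at $x_n$. Evaluating at $x_n$ shows that $a_{n+q(2L+i)}$ is a rational function of $i$ for large $i$.
\end{proof}

\section{Iteration along subvarieties}

In this section we show that a long piece of orbit of small height cannot lie on a hypersurface of small degree in the variables $t_X$. We fix a minimal sequence of dimension at most $d$. From now on, $C$ denotes positive numbers, not always the same, which depend only on $d$. We denote by $P_0$ a sufficiently large number which depends only on $d$ and on the data of \S\ref{sec:ring}.

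\subsection{Points of small height on a hypersurface}

The following lemma is a crude form of the $p$-adic determinant method of \cite{HB}. Much sharper bounds, also polynomial in the degree, are in \cite{CCDN}. We include the short proof.

\begin{Lemma}\label{lem:HB}
Let $1\leq e\leq d$. Let $M\in\Z[t_1,\dots,t_e,S]$ be irreducible of degree $D$, with $\deg_SM\geq1$. Let $H\geq2$, and let $\Sigma\subset\Q^{e+1}$ be a set of zeros of $M$ whose coordinates have height at most $H$.

\emph{(i)} Let $E\geq\max(D,H)$. Either some nonzero $G\in\Z[t]$ of degree at most $E^2$ vanishes on $\Sigma$, or $\log\|M\|\leq E^C$.

\emph{(ii)} If $D/H^e$ is large enough in terms of $d$, then some nonzero $G\in\Z[t]$ of degree at most $D^C$ vanishes on $\Sigma$.
\end{Lemma}

\begin{proof}
If a polynomial $M'$ vanishes on $\Sigma$ and is not divisible by $M$, then the resultant of $M$ and $M'$ in $S$ is nonzero, vanishes on $\Sigma$, and has degree at most $D\deg M'$. We use this twice.

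(i) The polynomials of degree at most $D$ which vanish on $\Sigma$ form the kernel of an integer matrix with at most $(E+1)^{e+1}$ columns and with entries bounded by $\exp((e+1)E^2)$. If this kernel has dimension at least two, we take a resultant. Otherwise it is spanned by the primitive polynomial $M$, and Cramer's rule gives the bound on $\|M\|$.

(ii) By (i) with $E=D$, we can assume $\log\|M\|\leq D^C$. Let $z\in\Sigma$ satisfy $\partial_SM(z)\neq0$. The product of the denominators of the coordinates of $z$ and the numerator of $\partial_SM(z)$ is at most $\exp(D^C)$ in absolute value. By Chebyshev's estimate, some prime $p(z)\leq D^C$ does not divide it. We group these points according to $p(z)$ and to their reduction modulo $p(z)$. There are at most $D^C$ groups.

Fix a group, with prime $p$, and a point $(t^0,s^0)$ in it. By Hensel's lemma there is $\Theta\in\Z_p[[y_1,\dots,y_e]]$ such that each point of the group is $(t^0+y,\Theta(y))$ for some $y\in(p\Z_p)^e$. Let $\mu=\binom{D+e}{e+1}$. Evaluate the $\mu$ monomials in $(t,S)$ of degree less than $D$ at $\mu$ points $y^{(1)},\dots,y^{(\mu)}$ of the group, and take the determinant.

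By multilinearity, it is a convergent sum of $\Z_p$-multiples of determinants $\det((y^{(i)})^{\alpha_j})$, with distinct $\alpha_1,\dots,\alpha_\mu\in\N^e$. At least half of the $\alpha_j$ have $|\alpha_j|\geq k$, where $k=\lfloor(\mu/2)^{1/e}\rfloor$. So the determinant is divisible by $p^{\lceil k\mu/2\rceil}$. After we clear the denominators, which are prime to $p$, it is an integer bounded by $\mu!\exp((e+1)DH\mu)$. It therefore vanishes if
$$\tfrac12k\log2>\log\mu+(e+1)DH .$$
This holds when $D/H^e$ is large, because $k$ is of order $D^{1+1/e}$.

Thus each group lies in the zero set of a nonzero polynomial of degree less than $D$. The product $M'$ of these polynomials and of $\partial_SM$ vanishes on $\Sigma$, has degree at most $D^C$, and is not divisible by $M$. We take the resultant.
\end{proof}

\subsection{Slow and fast subvarieties}

\begin{Definition}
Let $I=[n_0,n_0+N)$ be an interval. We say that $I$ is \emph{$P$-low} if
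$$\sum_{n_0\leq n<n_0+3N}h(a_n)\leq PN .$$
\end{Definition}

A $P$-low interval is $P'$-low for all $P'\geq P$. At most $N/P^2$ terms of the sum above exceed $P^3$. So if $N\geq P\geq P_0$, then for each $i\leq2N$,
\begin{equation}\label{eq:markov}
\#\big\{n\in I:\ \max\big(h(a_n),\dots,h(a_{n+r-1}),h(a_{n+i})\big)>P^3\big\}\leq\frac{(r+1)N}{P^2}\leq\frac N{2P}.
\end{equation}

\begin{Proposition}\label{prop:dich}
Let $I$ be a $P$-low interval of length $N$, with $N\geq P\geq P_0$. Let $Z$ be a subvariety of degree at most $P$. At least one of the following holds.

\emph{(slow)} $\hgt_Z(\phi_i)\leq P^{3d+1}$ for all $i\leq2N$.

\emph{(fast)} Some nonzero $G\in\Z[t_Z]$ of degree at most $P^C$ vanishes at $x_n$ for all $n\in I$ such that $x_n\in Z$, with at most $N/(2P)$ exceptions.
\end{Proposition}

\begin{proof}
Let $i\leq2N$ be the least index with $\hgt_Z(\phi_i)>P^{3d+1}$, if there is one. Then $t_Z$ is not empty. By Lemma \ref{lem:jump}, $i\geq r$ and $\hgt_Z(\phi_i)\leq BP^{3d+1}$. By (\ref{eq:ht1}), the polynomial $M_{\phi_i}$ relative to $t_Z$ has degree between $P^{3d+1}$ and $P^{3d+4}$. It vanishes at $(t_Z(x_n),a_{n+i})$ whenever $x_n\in Z$. We discard the indices counted in (\ref{eq:markov}) and apply Lemma \ref{lem:HB} (ii) with $H=P^3$.
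\end{proof}

\subsection{The descent}

\begin{Proposition}\label{prop:descent}
Let $I$ be a $P$-low interval of length $N$, with $P\geq P_0$ and $N\geq4P$. Let $Z$ be a subvariety of degree at most $P$, with $W_0(Z)\neq W_0(X)$, which contains $x_n$ for at least $N/P$ indices $n\in I$. Then some subvariety $Z'\subsetneq Z$ of degree at most $P^C$ contains $x_n$ for at least $N/P^C$ indices $n\in I$.
\end{Proposition}

\begin{proof}
Write $t=t_Z=(t_1,\dots,t_e)$ and $W_i=W_i(Z)$. Let $\mathcal N=\{n\in I:x_n\in Z\}$. It suffices to find a nonzero $G\in\Z[t]$, of degree at most $P^C$, which vanishes at $x_n$ for at least $N/(8P^2)$ elements $n$ of $\mathcal N$. Indeed, $G(t)$ is not zero on $Z$, and by (D2) one component of $Z\cap\{G=0\}$ can serve as $Z'$. (If $e=0$ no such $G$ exists, so the argument shows that this case does not occur.)

In the fast case of Proposition \ref{prop:dich} we have such a $G$. Assume that we are in the slow case. There are at least $3N/(4P)$ gaps between consecutive elements of $\mathcal N$, and fewer than $N/(2P)$ of them exceed $2P$. So for some $j$ with $1\leq j\leq2P$, the set
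$$\mathcal N_j=\{n\in\mathcal N:\ n+j\in\mathcal N\}$$
has at least $N/(8P^2)$ elements. The coordinates of $\pi_j$ satisfy $\hgt_Z\leq P^{3d+1}$. We compare $W_j$ with $W_0$.

(a) Suppose $W_j=W_0$. Let $\p$ be the prime of $Z$. Lemma \ref{lem:memory} (i), applied to $\p$ and $\tau^{-j}(\p)$, gives $W_{i+j}=W_i$ for all $i$. For $n\in\mathcal N$ we get $\pi_0(x_{n+kj})\in W_{kj}=W_0$ for all $k$. These points $x_{n+kj}$ are dense in $X$, so $W_0=W_0(X)$. This is excluded.

(b) Suppose $W_j\not\subset W_0$. By (D1) and (D3), some polynomial $Q$ of degree at most $P$ vanishes on $W_0$ but not on $W_j$. The function $\chi=Q(\pi_j)\in\OO$ is nonzero on $Z$, and $\chi(x_n)=Q(\pi_0(x_{n+j}))=0$ for $n\in\mathcal N_j$. Hence $G=M_\chi(t,0)$ is nonzero and vanishes at these points. By (\ref{eq:ht2}) and Lemma \ref{lem:jump},
$$\deg G\leq P\hgt_Z(\chi)\leq rP^{3d+3}.$$

(c) Suppose $W_j\subsetneq W_0$. Then $\dim W_j<e$, so the $e$ functions $t'_l=\tau^j(t_l)$ are algebraically dependent on $Z$. Let $\Gamma\subset\A^e\times\A^e$ be the closure of the image of $Z$ under $(t,t')$. It has dimension $e$ and dominates the first factor. It lies in the set defined by the $e$ equations $M_{t'_l}(T,T'_l)=0$, each of degree at most $P^{3d+3}$. This set has finite generic fibre over the first factor, so $\Gamma$ is one of its components. By (D2), $\deg\Gamma\leq P^{C}$.

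The second projection of $\Gamma$ is not dense. By (D1) and (D3), some nonzero $G$ of degree at most $P^C$ satisfies $G(t')=0$ on $Z$. Thus $G(t)$ vanishes at $x_{n+j}$ for all $n\in\mathcal N_j$, and these indices $n+j$ belong to $\mathcal N$.
\end{proof}

\begin{Proposition}\label{prop:zero}
There is $C_1\geq1$, depending only on $d$, with the following property. Let $I$ be a $P$-low interval of length $N$, with $P\geq P_0$ and $N\geq P^{C_1}$. Then a nonzero $G\in\Z[t_X]$ of degree at most $P$ vanishes at $x_n$ for fewer than $N/2$ indices $n\in I$.
\end{Proposition}

\begin{proof}
Suppose not. By (D2), some component $Z$ of $X\cap\{G=0\}$ has degree at most $P^2$ and contains $x_n$ for at least $N/P^2$ indices $n\in I$. Since $G$ vanishes on $Z$ but not on $X$, every subvariety $Z'\subset Z$ has $W_0(Z')\neq W_0(X)$.

Let $C\geq1$ be the constant of Proposition \ref{prop:descent}, and take $C_1=2C^d+1$. We apply that proposition $d+1$ times, with the parameters $P^2,P^{2C},\dots,P^{2C^d}$. We obtain a strictly decreasing chain of $d+2$ nonempty irreducible closed subsets of $X$. This contradicts $\dim X\leq d$.
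\end{proof}

\section{Comparison between the orbit and the iterates}

We deduce from \S3 an upper bound for the size of the iterates, and we compare it with the lower bound of \S2.3.

\subsection{Recovering the iterates from the orbit}

Let $(a_n)$ be minimal and not quasi-rational. Then $\phi$ is not constant, so $t_X$ is not empty. The polynomials $M_{\phi_i}$ below are relative to $t_X$.

\begin{Proposition}\label{prop:upper}
There is $C_2\geq1$, depending only on $d$, with the following property. If there is a $P$-low interval of length $N$, with $P\geq P_0$ and $N\geq P^{C_2}$, then
$$\max\big(\deg M_{\phi_i},\ \log\|M_{\phi_i}\|\big)\leq P^{C_2}\qquad\text{for all }i\leq2N .$$
\end{Proposition}

\begin{proof}
Apply Proposition \ref{prop:dich} to $Z=X$. If $C_2$ is large, the fast case contradicts Proposition \ref{prop:zero}, used with the parameter $P^C$. So we are in the slow case, and (\ref{eq:ht1}) gives $\deg M_{\phi_i}\leq E$ for $i\leq2N$, where $E=P^{3d+3}$.

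Fix $i\leq2N$. By (\ref{eq:markov}), for at least $N/2$ indices $n$ of the interval, the zero $(t_X(x_n),a_{n+i})$ of $M_{\phi_i}$ has coordinates of height at most $P^3$. Apply Lemma \ref{lem:HB} (i) to these zeros. If $C_2$ is large, the first alternative contradicts Proposition \ref{prop:zero}, used with the parameter $E^2$. Hence $\log\|M_{\phi_i}\|\leq E^C$.
\end{proof}

\subsection{End of the proof of the Theorem}

Let $(a_n)$ be minimal and not quasi-rational, and let $q$ be given by Proposition \ref{prop:size}. Put $\gamma=1/(C_2+1)$. For large $N$, let $P=N^\gamma$ and $L=\lceil P^{C_2}\rceil$. Then $P\geq P_0$ and $4qL\leq2N$. If some interval of length $N$ were $P$-low, Proposition \ref{prop:upper} would contradict Proposition \ref{prop:size}. Therefore, for all large $N$ and all $n_0$,
\begin{equation}\label{eq:final}
\sum_{n_0\leq n<n_0+3N}h(a_n)>N^{1+\gamma}.
\end{equation}

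Now let $(a_n)$ be any dynamical sequence which is not quasi-rational. Take $(b_n)$, $m$ and $q$ from Lemma \ref{lem:red}. Then (\ref{eq:final}) holds for $(b_n)$, with $\gamma$ depending only on $d\,[K:\Q]$. A long interval $I$ contains $3N$ consecutive terms of the progression $m+q\N$, with $N\geq|I|/(4q)$. So $N^{1+\gamma}=O(N+\sum_{n\in I}h(a_n))$, uniformly in $I$. This gives (\ref{eq:main1}) with $c=\gamma/2$, and proves (i).

Part (ii) was proved in \S2.2. For (iii), a quasi-rational sequence has height $O(\log n)$ by (\ref{eq:qr}), and a sequence of height $o(n^c)$ is quasi-rational by (i). If the upper limit in (\ref{eq:firstgap}) is finite, the sequence is quasi-rational, and (\ref{eq:qr}) shows that this limit is $\max_\rho\deg R_\rho$. \qed

\begin{Example}\label{ex:diff}
Let $(y_n)$ be a sequence in $K$ such that
$$y_{n+k}=R(n,y_n,\dots,y_{n+k-1}),$$
where $R$ is a rational function whose denominator does not vanish along the sequence. This includes the discrete Painlev\'e equations with coefficients rational in $n$. The sequence is dynamical, with $X=\A^{k+1}$. So either it is quasi-rational, or $\sum_{n<N}h(y_n)\geq N^{1+c}$ for all large $N$.

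The heights of the coefficients of the equation contribute only $O(N\log N)$ to such a sum. In the study of Diophantine integrability, a solution whose heights dominate those of the coefficients in this sense is called admissible, and this is taken as a hypothesis \cite{AH}. For coefficients rational in $n$, it holds for every solution which is not quasi-rational.
\end{Example}

\end{document}
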